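# The minimal spanning tree of a transitive expander with large girth or large degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G_n$ be vertex-transitive expanders with $n$ vertices and degree $d\ge 3$, and suppose that the girth or the degree tends to infinity, at any rate. Equip the minimal spanning tree of $G_n$, built from i.i.d. continuous edge weights, with the uniform measure, and divide its distances by $(d(d-1)n/(d-2)^2)^{1/3}$. We show that it converges in the Gromov–Hausdorff–Prokhorov topology to the scaling limit of the minimal spanning tree of the complete graph. The theorem applies to explicit graphs of bounded degree, such as the Ramanujan graphs of Lubotzky, Phillips and Sarnak. The proof uses neither randomness of the graph nor an expansion of the critical point.

## 1. Introduction

Assign independent Uniform$[0,1]$ weights to the edges of a finite connected graph. The *minimal spanning tree* (MST) is the spanning tree of smallest total weight. It depends only on the order of the weights, so every continuous weight distribution produces the same random tree.

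The total weight of the MST has been studied extensively since the theorem of Frieze [20] on the complete graph $K_n$. Its shape was understood much later. Frieze and McDiarmid [21] asked for the order of the diameter. Braunstein et al. [14] predicted from simulations that distances in the MST of a mean-field network are of order $n^{1/3}$. For $K_n$ this was proved by Addario-Berry, Broutin and Reed [2], and then refined as follows.

**Theorem 1.1** (Addario-Berry, Broutin, Goldschmidt and Miermont [1]). *The MST of $K_n$, with distances divided by $n^{1/3}$ and with the uniform probability measure, converges in distribution in the Gromov–Hausdorff–Prokhorov (GHP) topology to a compact measured real tree $\mathcal M$. Almost surely, $\mathcal M$ is binary and has Minkowski dimension $3$.*

Broutin and Marckert [15] later constructed $\mathcal M$ directly from Brownian motion.

The tree $\mathcal M$ is expected to be the limit on high-dimensional graphs in general. Addario-Berry and Sen [3] confirmed this for the random $3$-regular graph, where the limit is $6^{1/3}\mathcal M$. They did so by relating that graph to the kernel of a critical Erdős–Rényi component. Bhamidi and Sen [9] found different limits for heavy-tailed random graphs. Both works depend on the randomness of the graph. On a given sparse graph the critical point is not explicit, the vertices are not exchangeable, and deleting the giant cluster does not leave a graph of the same kind.

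For the uniform spanning tree, universality is known on deterministic high-dimensional graphs, including transitive expanders [32, 6]. Those proofs rest on Wilson's algorithm. The MST is governed instead by near-critical percolation. On finite transitive graphs, the orders of magnitude of critical clusters were found in [12, 30]. Blanc-Renaudie, Broutin and Nachmias [10] obtained their scaling limit on a class of graphs of diverging degree, which contains the hypercube and high-degree expanders of logarithmic girth. Blanc-Renaudie and Nachmias [11] obtained the limit of the cluster sizes on high-dimensional tori. These results concern the critical window, whereas the MST also depends on all the weights above it.

We prove that the MST converges to $\mathcal M$ on every sequence of transitive expanders whose girth or degree diverges. We know of no earlier identification of the limit on a deterministic family of bounded-degree expanders.

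### 1.1. Organization of the paper

Section 2 states the theorem. Sections 3 and 4 collect the facts we use about percolation, metric spaces and MSTs. Section 5 outlines the argument, Section 6 contains the proofs, and Section 7 discusses what remains open.

### 1.2. The graphs

We consider simple vertex-transitive graphs $G_n$ with $n$ vertices and degree $d=d_n\ge3$, where $n\to\infty$ along some sequence of integers.

**Assumption 1.2.**

(i) There is $\gamma>0$ such that the second largest adjacency eigenvalue of $G_n$ is at most $(1-\gamma)d$ for all $n$.

(ii) Either $d\to\infty$, or the girth of $G_n$ tends to infinity.

Bipartite graphs are allowed. Examples of bounded degree are the Ramanujan graphs of [27, 29], among them cubic ones, and the Cayley graphs of $\mathrm{SL}_2(\mathbb F_q)$ obtained by reducing free generators of a nonabelian free subgroup of $\mathrm{SL}_2(\mathbb Z)$ modulo primes $q$ [13]. Examples of diverging degree are Paley graphs, products of a fixed number of copies of a complete graph, and $K_n$ itself.

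## 2. Main results

For a metric measure space $X$ and $a>0$, let $aX$ be the same space with distances multiplied by $a$. Finite trees carry the graph distance and the uniform probability measure. Put
$$\beta=\beta_d=\left(\frac{d(d-1)}{(d-2)^2}\right)^{1/3}.$$

**Theorem 2.1.** *Under Assumption 1.2, the MST $M$ of $G_n$ satisfies*
$$\frac{1}{\beta_d\,n^{1/3}}\,M\ \xrightarrow{\ d\ }\ \mathcal M$$
*in the GHP topology.*

In particular, the diameter of $M$ and the distance between two uniform vertices, divided by $\beta_dn^{1/3}$, converge in distribution to their counterparts in $\mathcal M$.

**Remark.** We have $\beta_3=6^{1/3}$, the constant found in [3] for the random $3$-regular graph. For general $d$, $\beta_d$ is the constant conjectured in [3, Section 7] for the random $d$-regular graph. As $d\to\infty$, $\beta_d\to1$.

## 3. Definitions and preliminaries

### 3.1. Notation and conventions

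It suffices to prove Theorem 2.1 along subsequences, so we assume that $d$ is constant or tends to infinity. Constants $c,C$ depend only on $\gamma$, unless they carry subscripts.

Write $G=G_n$, and let $V$ be its vertex set, $o$ a fixed vertex, $\mathsf A$ the adjacency matrix and $P=\mathsf A/d$. An edge *touches* $S\subset V$ if it has an endpoint in $S$. The set of oriented edges from $S$ to $V\setminus S$ is $\partial S$. The number of edges between disjoint sets $A$ and $B$ is $\Delta(A,B)$.

The weights are $U_e$, and $e$ is *$p$-open* if $U_e\le p$. The cluster of $x$ is $\mathcal C(x)$, and $\mathcal C=\mathcal C(o)$. Let
$$\tau(x,y)=\tau_p(x,y)=\mathbb P_p(x\leftrightarrow y),\qquad \chi=\chi(p)=\mathbb E_p|\mathcal C|.$$
A superscript $H$ refers to percolation on a subgraph $H$, and a superscript $e$ to $G$ with the edge $e$ deleted. Thus $\chi^H(v)=\sum_y\tau^H(v,y)$, which is zero if $v\notin H$. A prime on $\tau$ or $\chi$ denotes the derivative in $p$.

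The $\ell^2$ norm is $\|\cdot\|$. We write $f^\circ$ for $f$ minus its mean, and $\|\cdot\|_\circ$ for the operator norm on functions of mean zero. By transitivity every row of $\tau$ sums to $\chi$, so $\tau$ preserves such functions.

### 3.2. Percolation inequalities

We use Russo's formula and the Harris and BK inequalities [22]. We also use the tree-graph bounds [4]:
$$\mathbb P(x\leftrightarrow y\leftrightarrow z)\le\sum_w\tau(x,w)\tau(y,w)\tau(z,w),\qquad \mathbb E|\mathcal C|^k\le C_k\chi^{2k-1}.$$
They hold in subgraphs too. By BK, for every $S\subset V$,
$$0\le\tau^H(v,y)-\tau^{H\setminus S}(v,y)\le\sum_{z\in S}\tau^H(v,z)\tau^H(z,y).\tag{3.1}$$

Given that $S$ is a $p$-cluster, the weights on $\partial S$ are i.i.d. uniform on $(p,1]$, and the weights of edges not touching $S$ are independent of them and have their original law.

Mark each vertex independently with probability $1-e^{-h}$, and let $\Gamma$ be the union of the clusters of a subgraph $H$ that contain a mark. Given $\Gamma$, the configuration on $H\setminus\Gamma$ is ordinary percolation. Moreover
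$$\mathbb P(v\in\Gamma)\le h\,\mathbb E\big[|\mathcal C|\wedge h^{-1}\big],\qquad \mathbb E\,\chi^{H\setminus\Gamma}(v)\le\mathbb E\big[|\mathcal C|\wedge h^{-1}\big].\tag{3.2}$$

Finally, let $m_*$ be the least integer such that the largest cluster has at least $m_*$ vertices with probability at most $1/e$. Hutchcroft [24, Theorem 2.2] proved that
$$\mathbb P(|\mathcal C|\ge tm_*)\le e^{1-t/9}\,\mathbb P(|\mathcal C|\ge m_*),\qquad t\ge1.\tag{3.3}$$

### 3.3. Topologies

The GHP distance between two compact metric probability spaces is the infimum, over isometric embeddings into a common space, of the larger of the Hausdorff and Prokhorov distances. We use the following criterion of Athreya, Löhr and Winter [7].

**Lemma 3.1.** *Let $(X_n,\mu_n)$ be random compact metric probability spaces. Suppose that for every $k$ the distance matrix of $k$ independent $\mu_n$-samples converges in law, and that $1/\inf_x\mu_n(B(x,r))$ is tight for every $r>0$. Then $X_n$ converges in law in the GHP topology. The law of the limit is determined by the limiting distance matrices.*

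### 3.4. The multiplicative coalescent

Given masses $x\in\ell^2$, join each pair $i,j$ at rate $x_ix_j$. The ordered component masses form the *multiplicative coalescent* started from $x$. Write $\sigma_k=\sum_i x_i^k$. Aldous [5, Proposition 4] proved the following. If along a sequence of initial masses and running times $q$,
$$\sigma_3/\sigma_2^3\to1,\qquad \max_i x_i/\sigma_2\to0,\qquad q-1/\sigma_2\to\lambda,\tag{3.4}$$
then the masses at time $q$ converge in law in $\ell^2$ to a sequence $\xi(\lambda)$. His statement for finite vectors extends to $\ell^2$ by truncation.

The sequence $\xi(\lambda)$ is also the limit of the rescaled component sizes of $G(n,n^{-1}+\lambda n^{-4/3})$. Almost surely $\xi_1(\lambda)>\xi_2(\lambda)>0$. In probability, $\xi_1(\lambda)\to0$ as $\lambda\to-\infty$, while $\xi_1(\lambda)\to\infty$ and $\xi_2(\lambda)\to0$ as $\lambda\to\infty$ [5, 28].

## 4. Properties of minimal spanning trees

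An edge belongs to $M$ exactly when no path of lighter edges joins its endpoints. This has the following consequences.

**(M1)** The restriction of $M$ to a $p$-cluster is the MST of that cluster. A path of $M$ that lies in a subgraph belongs to the minimal spanning forest of that subgraph.

**(M2)** For a fixed path $\pi$, the event $\{\pi\subset M\}$ is increasing in the weights of the edges outside $\pi$.

**(M3)** For $e\in M$, let $Z_e$ be the smallest weight of another edge joining the two components of $M\setminus e$. Given $M$ and the weights outside $M$, the weights $U_e$, $e\in M$, are independent and uniform on $[0,Z_e]$.

The *invasion* from $x$ starts with $\{x\}$ and repeatedly accepts the lightest boundary edge of the current set. This is Prim's algorithm, so it uses only edges of $M$. On entering a $p$-cluster, it fills that cluster before it accepts a weight above $p$. It does not examine an edge until one of its endpoints has been invaded.

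For a union $I$ of $p$-clusters, let $S(x,I)$ be the set of vertices invaded before the first vertex of $I$. It is a union of $p$-clusters.

**(M4)** If $x'\in S(x,I)$, then $S(x',I)$ contains every vertex of $S(x,I)$ that is invaded after $x'$.

To see this, let $u$ be the smallest level at which $x$ is connected to $I$. The invasion first fills the *pond* of vertices joined to $x$ by edges of weight less than $u$. It then crosses the edge of weight $u$ to a vertex $x^+$, and continues as the invasion from $x^+$ until it reaches $I$. The pond and $x^+$ are the same for all starting points in the pond, so (M4) follows by induction.

## 5. Idea of proof

We compare $G_n$ with $K_n$ in three ranges of $p$.

**Below the critical window**, $\tau$ nearly solves a matrix Riccati equation. The error is a triangle diagram, as in Aizenman and Newman [4]. The equation preserves a spectral gap for $\tau/\chi$, and the gap keeps the error small. The initial gap comes from expansion, as in the work of Nachmias and Peres [31] on infinite graphs. Operator norms of $\tau$ were studied by Hutchcroft [23], and a related bootstrap in $p$ appears in [18].

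**Inside the window**, large clusters merge at a rate proportional to the product of their sizes. We deduce this from a second-moment estimate for barely subcritical clusters, following the strategy of [8, 10]. We then recover distances from the coalescent itself. By (M3), the length of a path in $M$ is proportional to the number of its edges that arrived during a long interval of the window.

**Above the window**, we must show that the rest of the tree changes neither the metric nor the measure. The main estimate is that the invasion from any vertex reaches the giant cluster at level $p_*(1+\varepsilon)$ within $C\varepsilon^{-2}\log(n\varepsilon^3)$ steps. Here $p_*$ is a point in the window. This replaces the duality available on $K_n$. To prove it, we adapt the differential inequality of Duminil-Copin and Tassion [19] to show that every small set has many edges to large clusters. We combine this with the sprinkling argument of [17, Section 2], which its authors trace to Hutchcroft. For the measure, a martingale replaces the exchangeability used in [1, 3].

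## 6. Proof of Theorem 2.1

### 6.1. Reduction to two propositions

Lemma 6.3 below defines $p_*$. Put
$$p_\varepsilon=p_*(1+\varepsilon),\qquad \alpha=\left(\frac{d^2}{(d-1)(d-2)}\right)^{1/3},\qquad x_A=\frac{|A|}{\alpha n^{2/3}}.$$
Note that $\beta=\alpha^2(d-1)/d$. For a real number $\lambda_*$, let
$$p(\lambda)=p_*\Big(1+\frac{\lambda-\lambda_*}{\beta n^{1/3}}\Big),$$
and call $\lambda$ the *time*. Let $X^n(\lambda)$ be the ordered masses $x_A$ of the clusters at time $\lambda$. Let $\mathcal K_\lambda$ be the largest cluster, and $M_\lambda$ the restriction of $M$ to $\mathcal K_\lambda$.

**Proposition 6.1.** *Every subsequence has a further subsequence along which, for a suitable $\lambda_*$ and every $\lambda$:*

*(a) $X^n(\lambda)\to\xi(\lambda)$ in law in $\ell^2$;*

*(b) $M_\lambda/(\beta n^{1/3})$ converges in law in the GHP topology, to a space $\mathcal M_\lambda$ whose law depends only on $\lambda$.*

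**Proposition 6.2.** *Along such a subsequence, for every $r>0$,*
$$\lim_{\lambda\to\infty}\limsup_{n\to\infty}\mathbb P\big(d_{\mathrm{GHP}}(n^{-1/3}M_\lambda,\,n^{-1/3}M)>r\big)=0.$$

**Proof of Theorem 2.1.** Complete graphs satisfy Assumption 1.2. Applied to them, the two propositions and Theorem 1.1 show that $\mathcal M_\lambda\to\mathcal M$ in law as $\lambda\to\infty$. Applied to $G_n$, they now give convergence to $\mathcal M$ along a subsequence of every subsequence. ∎

### 6.2. Below the window

For an oriented edge $e=(u,v)$, define
$$\eta_e=\big[(\tau^e)^3(I+\mathsf A^e/d)\big](v,u).$$
Let $\eta$ be the average of $\eta_e$ over oriented edges, and let $\rho=\|\tau\|_\circ/\chi$.

**Lemma 6.3.** *There is $\delta_0>0$ such that, if $p_*$ is defined by $\chi(p_*)=\delta_0n^{1/3}$, then $(d-1)p_*\to1$. The following hold uniformly over $p\le p_*$ with $\chi(p)\ge n^{1/10}$.*

*(a) $\rho+\eta\le o(1)+C\chi^3/n$.*

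*(b) $\chi'=(1+O(\eta))\,d\chi^2/(1+p)^2$, and $\chi'\ge d\chi^2/5$.*

*(c) $\|\tau f\|\le C\chi^{1/8}\|f\|+C\chi n^{-1/2}\|f\|_1$ for all $f\ge0$.*

*(d) $\|\tau\mathbf 1_A\|_{\ell^2(A)}\le C|A|^{1/2}$ whenever $|A|\le 2n^{2/3}$.*

*Moreover $\chi(p_{-\varepsilon})\le C/\varepsilon$ for $0<\varepsilon<1$, and $\chi(p_{-\varepsilon})\ge c/\varepsilon$ for $n^{-1/3}\le\varepsilon\le n^{-1/8}$.*

**Proof.** *The differential equation.* Let $p\le2/3$. Conditioning on the state of $e=(u,v)$ gives
$$\tau(x,u)=\tau^e(x,u)+p\,\tau^e(x,v)-p\,\mathbb P^e(x\leftrightarrow u\leftrightarrow v),$$
and the same with $u$ and $v$ exchanged. Hence
$$\tau^e(x,u)=\frac{\tau(x,u)-p\,\tau(x,v)}{1-p^2}+O\big(\mathbb P^e(x\leftrightarrow u\leftrightarrow v)\big).\tag{6.1}$$
By the tree-graph bound, the error summed over $x$ is at most $C\chi\eta_e$.

Russo's formula and BK give
$$\tau'(x,y)=\sum_{e=(u,v)}\mathbb P^e(x\leftrightarrow u,\ v\leftrightarrow y,\ u\not\leftrightarrow v)\le(\tau\mathsf A\tau)(x,y).\tag{6.2}$$
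Condition on $\mathcal C(u)$ and apply (3.1) and the tree-graph bound. This shows that replacing the summand by $\tau^e(x,u)\tau^e(v,y)$ causes an error whose sum over $x,y$ is at most $\chi^2\eta_e$. With (6.1) we obtain
$$\tau'=\tau Q\tau+\mathcal E,\qquad Q=\frac{(1+p^2)\mathsf A-2pd\,I}{(1-p^2)^2},\qquad \sum_y|\mathcal E(x,y)|\le Cd\chi^2\eta.\tag{6.3}$$
The last bound holds for every $x$ because $\mathcal E$ is invariant under automorphisms. As $\mathcal E$ is symmetric, it also bounds the operator norm. The rows of $Q$ sum to $d/(1+p)^2$, which gives the first formula in (b).

*The initial condition.* Let $q_0=(1-1/\omega)/(d-1)$ with $\omega\ge2$. Entrywise, $\tau_{q_0}$ is at most the generating function of non-backtracking walks,
$$\mathsf G=(1-q_0^2)\big(I-q_0\mathsf A+q_0^2(d-1)I\big)^{-1}.$$
An eigenvalue $\mu$ of $\mathsf A$ gives the denominator $(1-q_0)/\omega+q_0(d-\mu)$. So $\mathsf G$ has row sums $(1+q_0)\omega$, and $\|\mathsf G\|_\circ\le C$.

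Fix $\omega$. By Assumption 1.2(ii), the exploration of $\mathcal C$ can be coupled, with probability tending to one, with the subcritical exploration on the $d$-regular tree, which dominates it. Thus $\chi(q_0)=(1+q_0)\omega-o(1)$, and $\mathsf G-\tau_{q_0}$ has norm $o(1)$.

Also $\eta(q_0)\to0$. Indeed, expand $\eta_e$ in walks from $v$ to $u$ that avoid $e$. Walks longer than $k$ have total weight tending to zero as $k\to\infty$, uniformly in $n$. Shorter walks do not exist if the girth is large, and they have weight $O_k(1/d)$ in any case.

We may therefore let $\omega\to\infty$ so slowly that $\omega\le\log n$, $\chi(q_0)\asymp\omega$ and $\rho(q_0)+\eta(q_0)\to0$. At $q_0$ we have $\|\tau f\|\le C\|f\|+C\chi n^{-1/2}\|f\|_1$ for $f\ge0$.

*The bootstrap.* Increase $p$ from $q_0$ for as long as $p\le 2/3$, $\chi\le\delta_0n^{1/3}$ and $\rho,\eta\le c_0$, where $c_0$ is a small constant. In this range $\chi'\ge d\chi^2/5$, so $p-q_0=O(1/(d\omega))$. For $f\ge0$, (6.2) gives
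$$\frac{\mathrm d}{\mathrm dp}\|\tau f\|^2\le2\langle\tau f,\tau\mathsf A\tau f\rangle\le2d\big(\chi^3\|f\|_1^2/n+\rho\chi\|\tau f\|^2\big).$$
Change variables to $\log\chi$. If $10c_0\le1/4$, Gronwall's inequality gives (c). Applying (c) twice,
$$\|\tau B\tau\delta_x\|\le C\big(\chi^{1/4}+\chi^2n^{-1/2}\big),\qquad B\in\{I,P\}.\tag{6.4}$$

By (6.2), the derivative of $(\tau^e)^3$ is at most $\tau\mathsf A\tau^3+\tau^2\mathsf A\tau^2+\tau^3\mathsf A\tau$. Cauchy–Schwarz and (6.4) bound each entry of this matrix by $Cd(\chi^{1/2}+\chi^4/n)$. Integrating with $\chi'\ge d\chi^2/5$,
$$\eta\le\eta(q_0)+C\omega^{-1/2}+C\chi^3/n.$$
By (6.3), the upper derivative of $\rho\chi$ is at most $Cd(\rho\chi)^2+Cd\chi^2\eta$. So
$$\frac{\mathrm d\rho}{\mathrm d\log\chi}\le-\rho+C\rho^2+C\eta\le-\rho/2+C\eta.$$
These two bounds give (a). If $\delta_0$ is small and $n$ is large, they keep $\rho$ and $\eta$ below $c_0/2$. So the range ends only at $p_*$.

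For (d), let $f\ge0$ be supported in $A$. By (6.2) and (c),
$$\langle f,\tau'\mathbf 1_A\rangle\le Cd\big(\chi^{1/4}+\chi^2|A|/n\big)\|f\|\,|A|^{1/2}.$$
Integration from $q_0$ gives $\langle f,\tau\mathbf 1_A\rangle\le C(1+\chi|A|/n)\|f\|\,|A|^{1/2}$, as required.

The final assertions follow by integrating $(1/\chi)'\asymp-d$ on $[q_0,p_*]$. Below $q_0$, use $\chi(p)\le2/(1-(d-1)p)$. ∎

**Lemma 6.4.** *Let $n^{-1/3}\le\varepsilon\le1/4$ and $p\le p_\varepsilon$.*

*(a) For $s\ge1$, $\mathbb P_p(|\mathcal C|\ge s)\le C(\varepsilon+s^{-1/2})$. Hence $\mathbb E_p[|\mathcal C|\wedge s]\le C(\varepsilon s+\sqrt s)$.*

*(b) If $\varepsilon\le\lambda n^{-1/3}$, then $\chi(p)\le C_\lambda n^{1/3}$.*

*(c) With probability at least $1-C\varepsilon$, no open self-avoiding path of length $\lceil1/\varepsilon\rceil$ starts at $o$.*

**Proof.** (a) We use the entropy method of [16, 25]. By increasing $\varepsilon$ we may assume $\varepsilon\ge s^{-1/2}$ and $p=p_\varepsilon$. The exploration of $\mathcal C$ at level $p_{-\varepsilon}$ examines on average at most $Cd/\varepsilon$ edges. So its relative entropy $\mathsf H$ with respect to the exploration at level $p_\varepsilon$ is at most $C\varepsilon$. The generalized Pinsker inequality says that the probabilities $a,b$ of an event under the two laws satisfy $(a-b)^2\le2\mathsf H\max(a,b)$. Thus
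$$\mathbb P_{p_\varepsilon}(|\mathcal C|\ge s)\le2\chi(p_{-\varepsilon})/s+8\mathsf H\le C\varepsilon.$$

(b) By (a) and Markov's inequality, $m_*\le C_\lambda n^{2/3}$. By (3.3), $\chi\le C\,\mathbb E[|\mathcal C|\wedge m_*]$. Apply (a) again.

(c) This is a version of the one-arm bound of Kozma and Nachmias [26] for paths that need not be geodesic. Let $a(\ell)$ be the probability at $p_*$ of an open self-avoiding path of length $\ell$ from $o$. Condition on the set $\Gamma$ of (3.2). A path of length $2\ell$ outside $\Gamma$ can be split at any of its first $\ell$ vertices, so BK gives, for $h\ge n^{-2/3}$,
$$a(2\ell)\le C\sqrt h+\frac{C}{\ell\sqrt h}\,a(\ell).$$
Take $\sqrt h=4C/\ell$. Induction gives $a(\ell)\le C'/\ell$ for $\ell\le n^{1/3}$. Raising $p_*$ to $p_\varepsilon$ multiplies $a(\ell)$ by at most $(1+\varepsilon)^\ell$. ∎

### 6.3. Barely subcritical clusters

Within the window, two clusters $A$ and $B$ merge at rate $(1+o(1))W(A,B)$ per unit of time, where
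$$W(A,B)=\frac{p_*}{(1-p_*)\beta n^{1/3}}\,\Delta(A,B).$$

**Proposition 6.5.** *Let $p=p_n$ satisfy $n^{0.32}\le\chi(p)=o(n^{1/3})$. Then, with the sum over pairs of $p$-clusters,*
$$\mathbb E\sum_{A\ne B}|W(A,B)-x_Ax_B|\,x_Ax_B=o(\chi^2n^{-2/3}),\tag{6.5}$$
$$\mathbb E|\mathcal C|^2=(1+o(1))\,\alpha^{-3}\chi^3.\tag{6.6}$$

**Proof.** Here $\rho,\eta\to0$ and $(d-1)p\to1$.

*Step 1: the two-point function is flat.* Let $\chi(q)=n^{0.3}$, and consider any level $s\le p$ with $\chi(s)\ge n^{0.31}$. By (6.2) and (6.4), $\|(\tau_s-\tau_q)\delta_o\|\le C\chi(s)n^{-1/2}$. For $B\in\{I,P\}$, split $\tau_s\delta_o$ into $(\tau_s-\tau_q)\delta_o$ and $\tau_q\delta_o$. Use the definition of $\rho$ on the first part and Lemma 6.3(c) on the second. This gives, uniformly in $s$,
$$\|(\tau_sB\tau_s\delta_o)^\circ\|\le C\rho\,\frac{\chi(s)^2}{\sqrt n}+C\chi(s)^{1/4}+C\,\frac{\chi(s)\chi(q)}{\sqrt n}=o\Big(\frac{\chi(s)^2}{\sqrt n}\Big).\tag{6.7}$$
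Integrating (6.3) from the level where $\chi=n^{0.31}$ now yields $\|(\tau_p\delta_o)^\circ\|_1=o(\chi)$.

Let $e=(u,v)$ and $f=(u',v')$ be independent uniform oriented edges. Apply (6.1) for $e$ in $G$, and then for $f$ in $G$ minus $e$. The errors have mean $O(\eta\chi/n)$. Together with (6.7), this shows that
$$\frac n\chi\,\tau^{e,f}(u,u')-\frac1{(1+p)^2}\to0\ \text{ in probability},\qquad \frac{n}{\chi^2}\,\tau^2(u,u')\to1\ \text{ in }L^2.\tag{6.8}$$

*Step 2: proof of (6.5).* Put $\kappa=(1-p)/(1+p)^2$ and $t(A,B)=\kappa d|A||B|/n$. Fix $\zeta>0$, and call a cluster big if it has at least $m=\zeta\chi^2$ vertices. By BK, and by Russo's formula with Lemma 6.3(b),
$$\mathbb E\sum_{A\ne B}t^2\le(\kappa d\chi)^2,\qquad \mathbb E\sum_{A\ne B}\Delta\, t=\kappa d(1-p)\chi'=(1+o(1))(\kappa d\chi)^2.$$
Pairs containing a cluster that is not big contribute at most $Cd^2\chi\,\mathbb E[|\mathcal C|\wedge m]\le C\sqrt\zeta\,d^2\chi^2$ to either sum. This follows by conditioning on that cluster.

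The sum of $\Delta^2$ over big pairs counts pairs $(e,f)$ with $u,u'$ in one big cluster and $v,v'$ in another. The terms with $e=f$ contribute at most $dn(\chi/m)^2=o(d^2\chi^2)$. In the other terms both edges are closed. So BK and Cauchy–Schwarz bound their expectation by $(1-p)^2\sum_{e,f}k(e,f)^2$, where
$$k(e,f)=\mathbb P^{e,f}\big(u\leftrightarrow u',\ |\mathcal C(u)|\ge m\big)\le\min\Big\{\tau^{e,f}(u,u'),\ \frac{\tau^2(u,u')}{\zeta\chi}\Big\}.$$
The second bound is the tree-graph inequality. By (6.8) and uniform integrability,
$$\mathbb E\sum_{\text{big}}\Delta^2\le(1+o(1))(\kappa d\chi)^2.$$

Therefore $\mathbb E\sum_{\rm big}(\Delta-t)^2\le(o(1)+C\sqrt\zeta)d^2\chi^2$. By Cauchy–Schwarz, and since $\zeta$ is arbitrary, $\mathbb E\sum_{A\ne B}|\Delta-t|\,t=o(d^2\chi^2)$. Finally, $pd/(1+p)^2=(1+o(1))(d-1)/d$ and $\beta=\alpha^2(d-1)/d$. So the factor that turns $\Delta$ into $W$ turns $t$ into $(1+o(1))x_Ax_B$. This proves (6.5).

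*Step 3: proof of (6.6).* The quantity $n\,\mathbb E|\mathcal C|^2$ is the expected number of ordered triples of vertices in a common cluster. Triples in which one vertex lies on the path of $M$ between the other two contribute $O(n\chi^2)$. Any other triple has a branch point $w$, with three edges $e_i=(w,v_i)$ leading toward its three vertices.

By BK, the contribution of a given $(w,v_1,v_2,v_3)$ is at most $p^3\prod_i\chi^{e_i}(v_i)$. By (6.1), $\chi^{e_i}(v_i)=\chi/(1+p)+O(\chi\eta_{e_i})$.

The same contribution is at least $p^3\,\mathbb E[\,|C_1||C_2||C_3|;\ C_0,\dots,C_3\text{ distinct}]$. Here $C_0,\dots,C_3$ are the clusters of $w,v_1,v_2,v_3$ after the three edges are deleted. Condition on $C_0,C_1,C_2$ and apply (3.1), followed by BK and the tree-graph bound. This replaces $|C_3|$ by $\chi^{e_3}(v_3)$ at a cost of at most
$$\chi^3\big[(\tau^{e_3})^3(v_3,w)+(\tau^{e_3})^3(v_3,v_1)+(\tau^{e_3})^3(v_3,v_2)\big].$$
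The average of this over the choices of edges is $O(\chi^3\eta)$. Treat $C_2$ and then $C_1$ in the same way. We obtain
$$\mathbb E|\mathcal C|^2=(1+o(1))\,d(d-1)(d-2)\Big(\frac{p\chi}{1+p}\Big)^3.$$
Since $p/(1+p)=(1+o(1))/d$, this is (6.6). ∎

### 6.4. Long paths meet large clusters

**Lemma 6.6.** *There is $c_1>0$ with the following property. Let $n^{-1/3}\le\varepsilon\le n^{-1/8}$ and $L\ge1$. For a path $\pi$ in $M$, let $J(\pi)$ be the number of $p_{-\varepsilon}$-clusters with at least $c_1\varepsilon^{-2}$ vertices that $\pi$ meets. With probability at least $1-Cn\varepsilon^3e^{-L}$, every $p_{4\varepsilon}$-open path $\pi$ in $M$ has length*
$$|\pi|\le C\big(L+J(\pi)\big)/\varepsilon.$$

**Proof.** Call the $p_{-\varepsilon}$-clusters *blobs*, and call those counted by $J$ *big*. Let $\ell(v,y)$ be the length of the longest $p_{-\varepsilon}$-open self-avoiding path from $v$ to $y$. Put $g(k)=\sum_y\mathbb P(v\leftrightarrow y,\ \ell(v,y)\ge k)$. Splitting a path at each of its first $j$ vertices gives $j\,g(k+j)\le\chi(p_{-\varepsilon})g(k)$. With $j=\lceil2\chi(p_{-\varepsilon})\rceil$, it follows that for a small $c$,
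$$\mathbb E\sum_{y\in\mathcal C(v)}e^{2c\varepsilon\ell(v,y)}\le C/\varepsilon.$$
Let $z\in(0,1)$. By Cauchy–Schwarz and Lemma 6.4(a), in every subgraph,
$$\mathbb E\sum_{y\in\mathcal C(v)}e^{c\varepsilon(\ell(v,y)+1)}z^{\mathbf 1\{\mathcal C(v)\text{ is big}\}}\le\psi:=C(c_1^{1/4}+z)/\varepsilon.$$

Give a path $\pi$ the weight $w(\pi)=e^{c\varepsilon|\pi|}z^{J(\pi)}$ if it lies in $M$ and is $p_{4\varepsilon}$-open, and weight zero otherwise. By (M1), such a path passes through a sequence of distinct blobs, joined by edges with weights in $(p_{-\varepsilon},p_{4\varepsilon}]$. Reveal these blobs in order. Each joining edge has conditional probability at most $C\varepsilon/d$, and each new blob is a cluster in the complement of the earlier ones. If $c_1$ and $z$ are small, then
$$\sum_{\pi\text{ from }o}\mathbb E\,w(\pi)\le\sum_{j\ge0}\psi\,(C\varepsilon\psi)^j\le C/\varepsilon.\tag{6.9}$$

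Let $\ell=\lceil1/\varepsilon\rceil$, and suppose that some path violates the conclusion with a large $C$. Then it has at least $\ell^2$ subpaths $\pi$ with $w(\pi)\ge e^L$ that extend at both ends by $p_{4\varepsilon}$-open paths of length $\ell$. The two extensions share no edge with each other or with $\pi$.

Fix $\pi$ and condition on its edge weights. These determine its segments between edges heavier than $p_{-\varepsilon}$, and on $\{\pi\subset M\}$ the number $J(\pi)$ counts the segments that lie in big blobs. So by (M2), $w(\pi)$ is increasing in the remaining weights. The existence of the extensions is decreasing in them, and has probability at most $C\varepsilon^2$ by BK and Lemma 6.4(c). By Harris's inequality and (6.9), a violation has probability at most
$$\ell^{-2}e^{-L}\cdot\frac{Cn}{\varepsilon}\cdot C\varepsilon^2\le Cn\varepsilon^3e^{-L}.\qquad∎$$

### 6.5. Proof of Proposition 6.1

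Take $\lambda_*=0$ until the end of Step 2. A bounded shift of time does not affect the estimates. Fix $\lambda$, let $T$ be large, and call the clusters at time $-T$ *blobs*.

*Step 1: blobs merge multiplicatively.* Condition on $B$ being a blob. Each edge of $\partial B$ is open at time $\lambda$ with probability at most $CTn^{-1/3}/d$. By Lemma 6.4(b), the expected number of vertices joined to $B$ at time $\lambda$ is at most $C_\lambda T|B|$. The same holds if we condition on two blobs.

Let $X_B(s)$ be the mass of the cluster containing $B$ at time $s$. Define
$$D(T,s)=\sum_{B,B'}|W(B,B')-x_Bx_{B'}|\,X_B(s)X_{B'}(s),$$
where the sum is over pairs of blobs lying in different clusters at time $s$. By BK and the preceding bound, for $-T\le s\le\lambda$,
$$\mathbb ED(T,s)\le C_\lambda T^2\,\mathbb E\sum_{B\ne B'}|W(B,B')-x_Bx_{B'}|\,x_Bx_{B'}.$$
Since $\chi(p(-T))\asymp n^{1/3}/T$, (6.5) shows that the right side tends to zero as $n\to\infty$ and then $T\to\infty$. Both $W$ and $x_Bx_{B'}$ are additive in each argument, so $D(T,s)$ increases with $T$. Hence, for every fixed $T$,
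$$\sup_{-T\le s\le\lambda}\mathbb ED(T,s)\to0.\tag{6.10}$$

Call a pair of vertices *$\zeta$-bad* if they are connected at time $\lambda$ and the path of $M$ between them meets a blob of mass at most $\zeta$. Such a pair has disjoint connections to that blob. So, by BK and Lemma 6.4(a),
$$\mathbb E\,\#\{\zeta\text{-bad pairs}\}\le C_\lambda T^2\,n\,\mathbb E_{p(-T)}\big[|\mathcal C|\wedge\alpha\zeta n^{2/3}\big]\le C_{\lambda,T}\sqrt\zeta\,n^{4/3}.\tag{6.11}$$

Form a graph on the blobs of mass greater than $\zeta$, using only the edges between them that are open at time $\lambda$. Let $\mathcal F_\zeta$ be its minimal spanning forest. The number of these blobs is tight. Given the blobs, the first arrival times for different pairs are independent, and by (6.10) their rates are $x_Bx_{B'}+o(1)$ with high probability. Thus $\mathcal F_\zeta$ is asymptotically the minimal spanning forest of the multiplicative coalescent on these masses, run for time $T+\lambda$.

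*Step 2: the masses.* By Lemma 6.4,
$$\mathbb E\sum_Ax_A^2\le C_\lambda,\qquad \mathbb E\sum_Ax_A^2\mathbf 1\{x_A\le\zeta\}\le C_\lambda\sqrt\zeta$$
for the clusters at time $\lambda$. So $X^n(\lambda)$ is tight in $\ell^2$. Pass to a subsequence along which, for every large integer $T$, $X^n(-T)$ converges in law to some $X(-T)$, and the mean of its $\sigma_2$ converges to some $1/t_T\asymp1/T$.

A connected pair of vertices that is not $\zeta$-bad lies in one tree of $\mathcal F_\zeta$. So (6.11) shows that the tree masses of $\mathcal F_\zeta$ approximate $X^n(\lambda)$ in $\ell^2$ as $\zeta\to0$. Consequently $X^n(\lambda)$ converges in law to the state $X(\lambda)$ of the multiplicative coalescent started from $X(-T)$ and run for time $T+\lambda$.

At time $-T$, BK and the tree-graph bounds give
$$\operatorname{Var}\sigma_k\le\mathbb E\sigma_{2k}\le C_kT^{3-4k}.$$
Together with (6.6), this shows that $X(-T)$ satisfies, in probability as $T\to\infty$,
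$$\sigma_3/\sigma_2^3\to1,\qquad \max_ix_i/\sigma_2\le\sigma_4^{1/4}/\sigma_2\to0,\qquad 1/\sigma_2-t_T\to0.$$
The numbers $T-t_T$ are bounded. Otherwise (3.4) and monotonicity in time would force $X_1(0)$ to be almost surely infinite or almost surely zero, whereas $X(0)$ lies in $\ell^2$ and dominates $X(-T)$. If $a$ is a limit point of $T-t_T$, then (3.4) shows that $X(\lambda)$ has the law of $\xi(\lambda+a)$. Taking $\lambda_*=a$ proves (a).

*Step 3: the distances.* For $x,y$ connected at time $\lambda$, let $\beta n^{1/3}\ell(x,y)$ be their distance in $M$. Let $\ell_T(x,y)$ be the number of edges on the path between them with weight above $p(-T)$. We claim that
$$\lim_{T\to\infty}\limsup_{n\to\infty}\ n^{-4/3}\,\mathbb E\sum_{x\leftrightarrow y}\big|\ell_T(x,y)/T-\ell(x,y)\big|=0.\tag{6.12}$$

Condition on $M$, on the weights outside $M$, and on the set of edges open at time $\lambda$. By (M3), $\ell_T(x,y)$ is a sum of independent Bernoulli variables, one for each edge of the path. Call an edge *exceptional* if $Z_e<p(-\sqrt T)$. For a non-exceptional edge the parameter is
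$$1-\frac{p(-T)}{Z_e\wedge p(\lambda)}=\frac{T+O(\sqrt T)}{\beta n^{1/3}},$$
and for an exceptional edge it is at most $CTn^{-1/3}$. By BK and Lemma 6.4(b), the expected total length of the paths is at most $n\chi(p(\lambda))^2\le C_\lambda n^{5/3}$.

An exceptional edge lies on a cycle that is open at time $-\sqrt T$. Split the path from $x$ to $y$ at its first and last visits to this cycle, and apply BK. The expected total number of exceptional edges on all the paths is at most
$$Cn\,\chi(p(\lambda))^2\,\eta\big(p(-\sqrt T)\big)\le C_\lambda n^{5/3}\big(o(1)+T^{-3/2}\big).$$
These bounds and the variance of a Bernoulli sum prove (6.12).

Now sample $k$ uniform vertices from $\mathcal K_\lambda$. By (6.11) and $\xi_1(\lambda)>\xi_2(\lambda)$, the following hold with probability tending to one as $n\to\infty$ and then $\zeta\to0$. The heaviest tree of $\mathcal F_\zeta$ lies in $\mathcal K_\lambda$ and carries all but a vanishing fraction of its mass, and no sampled pair is $\zeta$-bad. On this event, by (M1), $\ell_T$ is the graph distance in $\mathcal F_\zeta$.

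By Step 1 and part (a), the limiting law of $\mathcal F_\zeta$ with its masses depends only on $(T,\lambda,\zeta)$, for all but countably many $\zeta$. Let $\zeta\to0$ and then $T\to\infty$, using (6.12). The distance matrix of the sample converges in law, and its limit depends only on $\lambda$ and $k$.

*Step 4: small balls.* Apply Lemma 6.6 with $p_{-\varepsilon}=p(-T)$ and $L=4\log T$. With probability at least $1-C/T$, every blob has diameter at most $R_T=Cn^{1/3}(\log T)/T$ in $M$, and every path in $M_\lambda$ of length $R_T$ meets a blob with at least $cn^{2/3}/T^2$ vertices. Then every ball of radius $2R_T+1$ in $M_\lambda$ either covers $M_\lambda$ or contains such a blob. As $n^{-2/3}|\mathcal K_\lambda|$ is tight, Lemma 3.1 proves (b). ∎

### 6.6. Above the window

Let $N=\lfloor c_2n^{2/3}\rfloor$, where $c_2\le1$ is fixed in the next lemma. Call a cluster *large* if it has at least $N$ vertices. Let $\mathcal I_\varepsilon$ be the union of the large $p_\varepsilon$-clusters, and put $S^x(\varepsilon)=S(x,\mathcal I_\varepsilon)$.

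**Lemma 6.7.** *There are constants $c_2,\lambda_1$ such that, if $\lambda_1n^{-1/3}\le\varepsilon\le n^{-1/8}$ and $|A|\le2N$, then*
$$\sum_{(u,v)\in\partial A}\mathbb P_{p_\varepsilon}^{G\setminus A}\big(|\mathcal C(v)|\ge N\big)\ge c\,\varepsilon d|A|.$$

**Proof.** Take marks with $h=Kn^{-2/3}$, where $K$ is a large constant and $\lambda_1\ge\sqrt K$. For $p\in[p_*,p_\varepsilon]$, let $\Gamma$ be the union of the marked $p$-clusters of $G\setminus A$. Put $Y=V\setminus\Gamma\supset A$ and $g_p(v)=\mathbb P(v\in\Gamma)$. By (3.2) and Lemma 6.4(a), $g_p(v)\le C\varepsilon$. Russo's formula and conditioning on $\Gamma$ give
$$\frac{\mathrm d}{\mathrm dp}g_p(v)\ge\mathbb E\sum_{(w,w')\in\partial Y,\ w\notin A}\tau_p^{Y\setminus A}(v,w).\tag{6.13}$$

For $a\in A$, split an open path from $a$ at its first exit from $Y$. By BK,
$$1\le\frac{\chi^Y_{p_*}(a)}{\chi(p_*)}+p_*\sum_{(w,w')\in\partial Y}\tau^Y_{p_*}(a,w).\tag{6.14}$$
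Let $\varphi=\tau_{p_*}\mathbf 1_A$. By Lemma 6.3(d), both $\sum_{u\in A}\varphi(u)$ and $\sum_{u\in A}\varphi(u)^2$ are at most $C|A|$. For $w\notin A$, splitting a path at its last exit from $A$ gives
$$\sum_{a\in A}\tau^Y_{p_*}(a,w)\le p_*\sum_{(u,v)\in\partial A}\varphi(u)\,\tau_{p_*}^{Y\setminus A}(v,w).$$
For $w\in A$ the left side is at most $\varphi(w)$. Since $\Gamma$ grows with $p$, (3.2) at level $p_*$ gives $\mathbb E\chi_{p_*}^{Y\setminus A}(v)\le C/\sqrt h$.

Sum (6.14) over $a$, take expectations, and use (6.13):
$$|A|\le\frac{C|A|}{\sqrt h\,\chi(p_*)}+p_*\sum_{(u,v)\in\partial A}\varphi(u)g_p(v)+p_*^2\sum_{(u,v)\in\partial A}\varphi(u)\frac{\mathrm d}{\mathrm dp}g_p(v).$$
The first term is at most $|A|/4$ if $K$ is large. The second is at most $C\varepsilon|A|\le|A|/4$. Integrating the third over $[p_*,p_\varepsilon]$ gives
$$\sum_{(u,v)\in\partial A}\varphi(u)g_{p_\varepsilon}(v)\ge c\,\varepsilon d|A|.$$
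By Cauchy–Schwarz and $g_{p_\varepsilon}\le C\varepsilon$, the same bound holds without $\varphi$, with a smaller $c$.

Finally, the probability that the cluster of $v$ is marked but not large is at most $h\,\mathbb E[|\mathcal C|\wedge N]\le Ch(\varepsilon N+\sqrt N)$. This is at most $c\varepsilon/2$ if $c_2$ is small and $\lambda_1$ is large. ∎

**Lemma 6.8.** *Let $\varepsilon$ be as in Lemma 6.7, and let $L\ge2$ satisfy $m:=\lceil L\varepsilon^{-2}\rceil\le N$. Then*
$$\mathbb P\big(|S^o(2\varepsilon)|\ge m\big)\le Ce^{-cL},\tag{6.15}$$
$$\mathbb P\big(|S^x(2\varepsilon)|\ge2m\text{ for some }x\in\mathcal I_{4\varepsilon}\big)\le Cn\varepsilon^3e^{-cL}.\tag{6.16}$$

**Proof.** Stop the invasion from $o$ at the first time that it has at least $m$ vertices and all its boundary weights exceed $p_{2\varepsilon}$. Let $A$ be the invaded set. The event $F=\{|S^o(2\varepsilon)|\ge m\}$ says that $A$ contains no large $p_{2\varepsilon}$-cluster. It is determined by the edges touching $A$, and it implies $|A|\le 2N$. Given the weights of these edges, the others have their original law. So, by Lemma 6.7, on $F$ the variable
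$$Z=\varepsilon\,\Delta(A,\mathcal I_\varepsilon)/d$$
has conditional mean at least $cL$.

Now reveal the weights in a different order. Let $\mathscr H$ be generated by the set of $p_\varepsilon$-open edges and by all weights outside $\partial\mathcal I_\varepsilon$. Run the invasion from $o$ in $G\setminus\mathcal I_\varepsilon$, and list the edges to $\mathcal I_\varepsilon$ in the order in which they are met. The list is $\mathscr H$-measurable. Given $\mathscr H$, its edges are independently $p_{2\varepsilon}$-open with probability at least $c\varepsilon/d$. On $F$, the edges from $A$ form an initial segment of the list, and none of them is $p_{2\varepsilon}$-open. Therefore
$$\mathbb P(F,\ Z>t\mid\mathscr H)\le e^{-c't}.$$

Let $E$ be an event which on $F$ is determined by the edges touching $A$, and which on $F$ agrees with an event $\tilde E\in\mathscr H$. Then
$$cL\,\mathbb P(F\cap E)\le\mathbb E[Z;F\cap E]\le\tfrac12cL\,\mathbb P(F\cap E)+Ce^{-c''L}\,\mathbb P(\tilde E).$$
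Taking $E$ to be the sure event proves (6.15).

Next let $E$ be the event that the first $\lceil\varepsilon^{-2}\rceil$ invaded vertices are reached by $p_{4\varepsilon}$-open edges. Let $\tilde E$ be the same event for the invasion in $G\setminus\mathcal I_\varepsilon$. By Lemma 6.4(a), $\mathbb P(\tilde E)\le C\varepsilon$. Since $o\in\mathcal I_{4\varepsilon}$ implies $E$,
$$\mathbb P\big(o\in\mathcal I_{4\varepsilon},\ |S^o(2\varepsilon)|\ge m\big)\le C\varepsilon e^{-cL}.$$
If $x$ is as in (6.16), then by (M4) each of the first $m$ vertices $x'$ invaded from $x$ lies in $\mathcal I_{4\varepsilon}$ and has $|S^{x'}(2\varepsilon)|\ge m$. Markov's inequality for the number of such vertices proves (6.16). ∎

For large $\lambda$, define $\varepsilon_0$ by $p_{\varepsilon_0}=p(\lambda)$, and put $\varepsilon_k=2^k\varepsilon_0$. Let $k^*$ be the last index with $\varepsilon_k\le n^{-1/8}$. For a large constant $C_1$, put
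$$m_k=\big\lceil C_1\varepsilon_k^{-2}\log(n\varepsilon_k^3)\big\rceil.$$

**Proposition 6.9.** *There are events $\mathcal G_\lambda$ with $\lim_{\lambda\to\infty}\liminf_n\mathbb P(\mathcal G_\lambda)=1$ on which:*

*(i) $\mathcal I_{\varepsilon_0}=\mathcal K_\lambda$, and $\mathcal I_{\varepsilon_k}$ is a single cluster for every $k\le k^*$;*

*(ii) $|S^x(\varepsilon_k)|<m_k<N$ for all $x\in V$ and $k\le k^*$;*

*(iii) every vertex is within distance $Cn^{1/3}(\log\lambda)/\lambda$ of $\mathcal K_\lambda$ in $M$.*

**Proof.** By Proposition 6.1(a), $\mathcal I_{\varepsilon_0}=\mathcal K_\lambda$ with probability tending to one. For each $k<k^*$, apply (6.16) and Lemma 6.6 with $\varepsilon=\varepsilon_k/2$ and $L=L_k=C\log(n\varepsilon_k^3)$. The failure probabilities sum to at most $C\sum_k(n\varepsilon_k^3)^{-1}\le C\lambda^{-3}$. By (6.15) and a union bound, we may also assume that $|S^x(\varepsilon_{k^*})|\le CL_{k^*}\varepsilon_{k^*}^{-2}=o(n^{1/3})$ for every $x$.

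From any $x\in\mathcal I_{\varepsilon_{k+1}}$, the invasion reaches $\mathcal I_{\varepsilon_k}$ within $CL_k\varepsilon_k^{-2}<N$ steps. So it does this before leaving the $p_{\varepsilon_{k+1}}$-cluster of $x$. This proves (i) by induction.

The path of $M$ from $x$ to $\mathcal I_{\varepsilon_k}$ is $p_{\varepsilon_{k+1}}$-open and, apart from its last vertex, lies in $S^x(\varepsilon_k)$. Hence it has $J\le CL_k$ and length at most $CL_k/\varepsilon_k$.

Once the invasion from an arbitrary vertex enters $\mathcal I_{\varepsilon_{k+1}}$, it continues as the invasion from its entry point until it reaches $\mathcal I_{\varepsilon_k}$. Summing the volumes over the scales gives (ii), and summing the lengths gives (iii). ∎

On $\mathcal G_\lambda$, a cluster at any level $p\ge p_{\varepsilon_k}$ that does not contain $\mathcal K_\lambda$ has fewer than $m_k$ vertices. Indeed, it lies in $S^x(\varepsilon_k)$ for each of its vertices $x$.

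### 6.7. The measure

Fix $\lambda<\lambda'$. Let $A_1,A_2,\dots$ be the clusters absorbed during $(\lambda,\lambda']$, in order, by the cluster containing $\mathcal K_\lambda$. Put $A_0=\mathcal K_\lambda$ and $\mathcal K^i=A_0\cup\dots\cup A_i$. Let $\theta_i$ be the fraction of vertices whose path in $M$ to $\bigcup_jA_j$ ends in $A_i$.

**Lemma 6.10.** *Let $n\to\infty$, $\zeta\to0$, $\lambda'\to\infty$ and $\lambda\to\infty$, in this order. Then the following quantities tend to zero in probability:*
$$\text{(a)}\ \sum_{i\ge1}\frac{|A_i|^2}{N^2},\qquad \text{(b)}\ \theta_0+\sum_{i\ge1:\ x_{A_i}\le\zeta}\theta_i,\qquad \text{(c)}\ \sum_{i\ge1}\theta_i^2.$$

**Proof.** (a) On $\mathcal G_\lambda$, the sum is at most $N^{-2}\sum_km_k|\mathcal I_{\varepsilon_{k+1}}|$. Since $\mathbb E|\mathcal I_{\varepsilon_{k+1}}|\le Cn\varepsilon_k$, this has mean at most $C(\log\lambda)/\lambda$.

(b) Work on $\mathcal G_\lambda\cap\mathcal G_{\lambda'}$, and use the scales $\varepsilon_k$ associated with $\lambda'$. Run the invasion from a uniform vertex until it enters $\mathcal K_{\lambda'}$. Let $Y$ be the number of accepted edges with weight above $p(\lambda')$.

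At most $m_{k^*}=o(n^{1/3})$ of these edges are heavier than $p_{\varepsilon_{k^*}}$. One with weight in $(p_{\varepsilon_k},p_{\varepsilon_{k+1}}]$ touches one of the first $m_k$ invaded vertices. Each new vertex reveals at most $d$ new weights. So
$$\mathbb E[Y;\mathcal G_{\lambda'}]\le o(n^{1/3})+C\sum_k\varepsilon_km_k\le Cn^{1/3}(\log\lambda')/\lambda'.$$
Thus $Y<n^{1/3}/\sqrt{\lambda'}$ with probability tending to one.

Whenever the invasion enters a new $p(\lambda')$-cluster at a vertex $v$, the clusters of $v$ at all times up to $\lambda'$ are determined by unexamined weights. The conditional probability that $v$ is in a large cluster at time $\lambda$ is at most $C\lambda n^{-1/3}$.

Consider also the event that the cluster of $v$, while of mass at most $\zeta$, joins a large cluster during $(\lambda,\lambda']$. Each boundary edge opens at rate at most $Cn^{-1/3}/d$, and leads to a large cluster with probability at most $C\lambda'n^{-1/3}$. By Lemma 6.4(a), this event has conditional probability at most $C_{\lambda'}\sqrt\zeta\,n^{-1/3}$.

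Take a union bound over the first $n^{1/3}/\sqrt{\lambda'}$ clusters. The mean of (b) is at most $C\lambda/\sqrt{\lambda'}+C_{\lambda'}\sqrt\zeta$, plus terms that vanish in the stated limit.

(c) Use the scales associated with $\lambda$. Let $y,y'$ be independent uniform vertices. If their paths end in the same $A_i$ with $i\ge1$, then $S^y(\varepsilon_0)$ and $S^{y'}(\varepsilon_0)$ intersect on $\mathcal G_\lambda$. We bound the probability of this intersection.

Let $S$ consist of the first $m_0$ vertices invaded from $y$. Condition on the edges accepted so far, in order, and on their weights. The weights in $G\setminus S$ have their original law. The weights on $\partial S$ are independent of them and of each other, and each is uniform on an interval $[t_e,1]$.

On $\mathcal G_\lambda$ we have $S^y(\varepsilon_0)\subset S\subset S^y(\varepsilon_0)\cup\mathcal K_\lambda$. So an intersection requires the invasion from $y'$ to enter $S$ before it reaches $\mathcal K_\lambda$. Until then it agrees with the invasion in $G\setminus S$.

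Put $j_0=m_{k^*}\le Cn^{1/4}\log n$. Define an *auxiliary invasion* from $y'$ by giving the edges touching $S$ new uniform weights. By transitivity its $j$-th vertex is uniform. So its first $j_0$ vertices meet $S$ with probability at most $j_0m_0/n=o(1)$. The same bound holds for the true invasion, because the true weights on $\partial S$ are stochastically larger.

If the entry into $S$ comes later, then on $\mathcal G_\lambda$ it uses an edge with weight in $(p_{\varepsilon_k},p_{\varepsilon_{k+1}}]$ for some $k<k^*$. That edge starts at one of the first $m_k$ invaded vertices.

Call the $j$-th vertex of the invasion in $G\setminus S$ *regular* if two conditions hold:

- the first $j\wedge j_0$ vertices of the auxiliary invasion avoid $S$;
- the vertices numbered $j_0+1,\dots,j$ were reached by $p_{\varepsilon_{k^*}}$-open edges.

Let $\nu_k(u)$ be the probability that $u$ is regular and among the first $m_k$ vertices. Then $\|\nu_k\|_1\le m_k$. The probability of an intersection on $\mathcal G_\lambda$ is at most
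$$o(1)+C\sum_{k<k^*}\varepsilon_k\,m_0\,\mathbb E\|\nu_k\|_\infty.\tag{6.17}$$

Let $b=p_{-\varepsilon_{k^*}}$. Trace the invasion tree backward from a regular vertex $u$ along $b$-open edges. We reach either one of the first $j_0$ vertices, or an edge with weight in $(b,p_{\varepsilon_{k^*}}]$ leaving an earlier regular vertex. In both cases the edges traced were unexamined when that earlier vertex was invaded. Therefore
$$\nu_k\le\frac{j_0\,\chi(b)}n+B\nu_k,\qquad B=C\varepsilon_{k^*}\tau_bP.$$
The matrix $B$ has bounded row and column sums. By Lemma 6.3(c), both $B$ and its transpose satisfy
$$\|Bf\|\le Cn^{-7/64}\|f\|+Cn^{-1/2}\|f\|_1,\qquad f\ge0.$$
Five applications of each give $B^{10}(x,x')\le C/n$. Iterating the inequality for $\nu_k$ ten times,
$$\|\nu_k\|_\infty\le C(n^{2/5}+m_k)/n.$$
Hence (6.17) is at most $o(1)+C(\log\lambda)^2/\lambda^3$. ∎

**Proof of Proposition 6.2.** Proposition 6.9(iii) controls the Hausdorff distance between $M_\lambda$ and $M$. It remains to compare their measures.

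Fix $r>0$. By Proposition 6.9 and Step 4 of Section 6.5, we can choose $\lambda_0$, then $T$, then $R$, so that the following hold with probability at least $1-r$ for large $n$. The event $\mathcal G_{\lambda_0}$ occurs, and every vertex is within $rn^{1/3}$ of $\mathcal K_{\lambda_0}$. The tree $M_{\lambda_0}$ is partitioned into at most $R$ cells of diameter at most $rn^{1/3}$. Each cell is a union of clusters at time $-T$, and the partition is determined at time $\lambda_0$.

Extend the cells to $V$ by assigning each vertex to the cell of its nearest point of $\mathcal K_{\lambda_0}$ in $M$. They now have diameter at most $3rn^{1/3}$. Let $g$ be the indicator of one cell, and $F_i$ its average over $\mathcal K^i$. Since $R$ is fixed, it suffices to show that
$$\frac1n\sum_xg(x)-F_0\to0\tag{6.18}$$
in probability, in the order of limits of Lemma 6.10. We may restrict to the event that $\mathcal K_{\lambda_0}\subset\mathcal K_\lambda$ and $|\mathcal K_\lambda|\ge N$. This event is determined at time $\lambda$, and it holds on $\mathcal G_{\lambda_0}$.

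Let $w_i\in\mathcal K^{i-1}$ be the endpoint of the edge that absorbs $A_i$. Then $g$ equals $g(w_i)$ on $A_i$. Condition on:

- the open edges and their weights at time $\lambda$;
- the process of partitions into clusters during $[\lambda,\lambda']$;
- the weights of all edges between distinct clusters at time $\lambda'$.

This determines every $A_i$ and $\theta_i$. The absorbing edges remain independent, and the $i$-th one is uniform among the edges between $A_i$ and $\mathcal K^{i-1}$. Let $\tilde F_i$ be the average of $g$ over the endpoints in $\mathcal K^{i-1}$ of those edges. Then $g(w_i)-\tilde F_i$ are conditionally martingale differences, bounded by $1$.

We claim that $\Theta=\sum_ix_{A_i}|\tilde F_i-F_{i-1}|$ tends to zero in probability as $n\to\infty$. At time $s$, let $\mathcal K$ be the absorbing cluster and $F$ the average of $g$ on it. Another cluster $A$ is absorbed at rate $(1+o(1))W(A,\mathcal K)$. Let $\tilde F$ be the corresponding endpoint average. Summing over the time $-T$ clusters $B\subset\mathcal K$, on each of which $g$ is constant,
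$$W(A,\mathcal K)(\tilde F-F)=\sum_B\big(g(B)-F\big)\big(W(A,B)-x_Ax_B\big).$$
Since $x_{\mathcal K}\ge c$, the compensator of $\Theta$ is at most $C\int_\lambda^{\lambda'}D(T,s)\,\mathrm ds$. The claim follows from (6.10).

Now
$$F_i-F_{i-1}=\frac{|A_i|}{|\mathcal K^i|}\big(g(w_i)-F_{i-1}\big).$$
So $F_i-F_0$ differs by at most $C\Theta$ from a martingale whose conditional variance is at most $\sum_j|A_j|^2/N^2$. By Doob's inequality and Lemma 6.10(a), $\max_i|F_i-F_0|\to0$ in probability. Finally,
$$\frac1n\sum_xg(x)-F_0=O(\theta_0)+\sum_{i\ge1}\theta_i\big(g(w_i)-\tilde F_i\big)+\sum_{i\ge1}\theta_i\big(\tilde F_i-F_{i-1}\big)+\sum_{i\ge1}\theta_i\big(F_{i-1}-F_0\big).$$
The first sum has conditional variance at most $\sum_{i\ge1}\theta_i^2$. The second is bounded in absolute value by $\Theta/\zeta+\sum_{x_{A_i}\le\zeta}\theta_i$. The third is bounded by $\max_i|F_i-F_0|$. Lemma 6.10(b) and (c) now give (6.18). ∎

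## 7. Discussion

**(a) Bounded degree with short cycles.** Theorem 2.1 does not cover transitive expanders whose degree and girth both stay bounded. We expect the limit to be a multiple of $\mathcal M$ there too, with a constant that depends on the local structure. Assumption 1.2(ii) enters the proof in two ways. It supplies the initial condition in Lemma 6.3. It also makes $\eta$ vanish, which gives the exact constants in Proposition 6.5 and in (6.12). With short cycles, these computations would have to be replaced by laws of large numbers.

**(b) Graphs that are not transitive.** Transitivity makes the mean cluster size the same at every vertex. On a general regular expander it may vary, and one would need to work with the leading eigenvector of $\tau$ in place of the constant vector. We expect Theorem 2.1 to hold for all regular graphs satisfying Assumption 1.2, but we have not proved this.
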